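\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\la}{\lessapprox}
\newcommand{\ep}{\varepsilon}
\newcommand{\w}{\mathsf w}
\newcommand{\rr}{\mathsf r}
\newcommand{\ff}{\mathfrak f}
\newcommand{\HS}{\operatorname{HS}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Global random dynamics for NLS on the $2d$ sphere]
{Almost sure global well-posedness for the nonlinear Schr\"odinger
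equation on the $2d$ sphere at all positive regularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing cubic Schr\"odinger equation on $\Sp$ is almost
surely globally well-posed for Gaussian data of covariance
$(1-\Delta)^{-\alpha}$, for every $\alpha>1$. This solves the globalization
problem posed by Burq, Camps, Sun and Tzvetkov in the whole range of their
local theory. The solutions are H\"older continuous and grow at most
polynomially in time. No invariant or quasi-invariant measure is used.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Context}
The cubic nonlinear Schr\"odinger equation (NLS) is locally well-posed in $H^s$
for $s>\frac12$ on every compact surface \cite{BGT1}, and for $s>\frac14$ on
$\Sp$ \cite{BGT2}. In the defocusing case, Hani \cite{Ha} proved global
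well-posedness for $s>\frac23$. On the flat torus, Herr and Kwak \cite{HK}
reached every $s>0$. On the sphere, concentration on great circles destroys the
uniform continuity of the flow below $H^{1/4}$.

Burq, Camps, Sun and Tzvetkov \cite{BCST} showed that Gaussian data of any
positive regularity on $\Sp$ nevertheless give rise to local solutions. They
left the globalization of these solutions as an open problem, and obtained it
only for a completely resonant model, which preserves the Gaussian measure. The
subsequent results of \cite{MSSZZ} on the sphere and of \cite{BCSTball} on the
ball are also local in time.

The usual globalization methods do not apply. Bourgain's argument \cite{Bo96}
needs an invariant measure. The high-low and energy methods \cite{Bo98,CO,BT}
need the nonlinear part of the solution to lie at the level of a conservation
law that controls the dynamics, here $H^1$. On $\Sp$, the first nonlinear Picard
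iterate is no smoother than the data \cite{BCLST}.

\subsection{Setup and main results}
We normalize the measure of $\Sp$ and set $A=1-\Delta$. Its eigenvalues are
$\lambda_n^2=n^2+n+1$. We write $\pi_n$ for the projector on the $n$-th
eigenspace, and $(\mathbf b_{n,k})_{|k|\le n}$ for an orthonormal basis of it.
As in \cite{BCST}, we consider
\begin{equation}\label{NLS}
i\partial_tu-Au=(|u|^2-2\|u\|_{L^2}^2)u,\qquad
u(0)=\phi_\alpha:=\sum_{n\ge0}\lambda_n^{-\alpha}\sum_{|k|\le n}g_{n,k}\mathbf b_{n,k},
\end{equation}
with independent standard complex Gaussians $g_{n,k}$. Almost surely,
$\phi_\alpha\in H^\sigma$ exactly when $\sigma<\alpha-1$. Multiplying $u$ by a
phase, one may replace $2\|u\|_{L^2}^2$ by any real constant.

Fix an even smooth function $m:\R\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$
on $[2,\infty)$, with $\sqrt{1-m^2}$ smooth. For dyadic $N$ set $S_N=m(A/N^2)$.

\begin{theorem}\label{main}
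Let $\alpha>1$. There are $\delta,C>0$ such that, almost surely, \eqref{NLS} has
a global solution $u$ which belongs to $C(\R;H^\sigma\cap C^0(\Sp))$ for every
$\sigma<\alpha-1$ and satisfies
\[
\|u(t)\|_{C^\delta(\Sp)}\le C_\omega(1+|t|)^C,\qquad t\in\R .
\]
On every interval containing $0$, it is the only solution in
$C_tL^2_x\cap L^2_{t,\mathrm{loc}}L^\infty_x$. For every $T$, the smooth solutions
with data $S_N\phi_\alpha$ converge to $u$ in probability in
$C([-T,T];H^\sigma\cap C^0)$.
\end{theorem}

The local solution of \cite{BCST} is the sum of a bounded function and an
element of $X^{s_0,b}$ with $s_0,b>\frac12$. By the Strichartz estimates it lies
in our uniqueness class, so Theorem~\ref{main} extends it to all times. To our
knowledge, global existence was previously available only for $\alpha>\frac53$,
through \cite{Ha}. We make no claim about the sharp spectral truncations of
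\cite{BCST} beyond their local time of convergence.

\subsection{The ansatz}
Let $(\xi_M)_{M\in2^{\mathbb N}}$ be independent complex white noises, and set
\[
\chi_M=A^{-\alpha/2}(S_M^2-S_{M/2}^2)^{1/2},\quad
\phi_{<N}=\sum_{M<N}\chi_M\xi_M,\quad \sigma_M=\E|\chi_M\xi_M(x)|^2 .
\]
Then $\phi_{<2N}$ has the law of $S_N\phi_\alpha$, and $\sigma_M$ does not depend
on $x$. Fix large dyadic numbers $N_0<N_*$. The dyadic numbers
$N\in[N_0,N_*)$ are called \emph{levels}. With $F(u)=|u|^2u$ and
$\mu_N=2\sum_{N_0\le M<N}\sigma_M$, let $u$ be the global smooth solution
\cite{BGT1} of
\begin{equation}\label{NLSN}
i\partial_tu=Au+F(u)-\mu_{N_*}u,\qquad u(0)=\phi_{<N_*}.
\end{equation}
At each level we construct a \emph{background} $b_N$. It solves NLS with data
$\phi_{<N}$, except for finitely many small jumps that keep it close to $u$. We
then transport a white noise $\zeta_N$ by the unitary flow with potential
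$2|b_N|^2$, and write
\begin{equation}\label{ansatz}
u=v+\sum_{N_0\le N<N_*}Z_N,\qquad Z_N=\chi_N\zeta_N .
\end{equation}

\begin{theorem}\label{quant}
Let $\alpha>1$. There are $\delta,\ep,c>0$ such that, for every large $N_0$,
there is an event of probability at least $1-e^{-c(\log N_0)^2}$ on which the
following holds. For all $N_*>N_0$, the solution of \eqref{NLSN} has a
decomposition \eqref{ansatz} on $[0,N_0^\ep]$ with
\[
\|v(t)\|_{H^1}\le N_0,\qquad \|v(t)\|_{H^{1+\delta}}\le N_0^{20},\qquad
\|Z_N(t)\|_{L^\infty}\le N^{-2\delta}.
\]
\end{theorem}

\subsection{Main ideas of the proof}
Let $K^2$ bound the energy of $v$, and let $N^{-s}$ be the $H^1$ size of one
Gaussian mode of frequency $N$. When $\alpha$ is close to $1$, the number $K$ is
almost as large as $N_0$.

\smallskip
\noindent\emph{-- Short descriptions in place of independence.}
The schemes of Bringmann \cite{Br} and Deng--Nahmod--Yue \cite{DNY1} rely on a
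potential that is independent of the high frequency data. Over long times the
true potential may depend chaotically on all the data. We show that the jumps of
$b_N$ can be described with about $K^2$ bits. By Gaussian isoperimetry and a
union bound over descriptions, independence can then be restored by moving the
data a distance $KN^{-s}\ll K$ in $H^1$. The invariance in law of $\zeta_N$
under a unitary flow comes from \cite{DNY2,BCST}.

\smallskip
\noindent\emph{-- Counting the jumps.}
We correct $b_N$ whenever $u-b_N$ violates a linear inequality that a Gaussian
field would satisfy. Each correction lowers the relative energy of a remainder,
as in the mistake bound for the perceptron \cite{No}. In return the remainder
obeys Gaussian bounds, in particular in $L^\infty$. Its relative energy
therefore grows at the additive rate $N^{-2s}K^2$ and not exponentially. This
step is inspired by determining modes \cite{FP} and by trace bounds for sums of
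Lyapunov exponents \cite{Ru}.

\smallskip
\noindent\emph{-- Dispersion.}
Interactions with $v$ are averaged over times $1/N$. For this we prove a
bilinear estimate for large solutions, in the spirit of interaction Morawetz
inequalities \cite{CKSTT,PV} and long-time Strichartz estimates \cite{Do}.
Interactions between Gaussian terms are averaged over times $K^{-2}$, using the
arithmetic of the spectrum.

\section{Dictionary of notations}\label{s:not}

\begin{itemize}
\item \emph{Parameters.} We set $s=\min(\alpha-1,\frac1{10})$, $\eta=s/100$,
$\delta=s/300$, and fix an integer $C_0\ge10^3/\delta$. Then $\ep$ is chosen
small and $N_0$ large. We put
\[
T=N_0^\ep,\qquad K=N_0^{1-s/2},\qquad K_N=KN^\eta,\qquad D_N=K_N^2N^{-\ep},
\]
and let $L_N$ be the least dyadic number above $KN^{\eta/2}$. Note that
$K\le N^{1-s/2}$ at every level.

\item \emph{Estimates.} At level $N$, $X\la Y$ means $X\lesssim N^{C\ep}Y$, where
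$C$ depends only on $\alpha$. If two levels occur, $N$ is the larger one. All
relevant frequencies are $O(N^{C_0})$, so $T$, logarithms and dyadic sums cost
$\la1$.

\item \emph{Projectors.} The frequencies $L,M,N$ are dyadic. We set
$\Pi_L=\mathbf 1_{A\le L^2}$, $P_L=\Pi_L-\Pi_{L/2}$,
$\widetilde P_L=\Pi_{2L}-\Pi_{L/4}$ and $\Pi^N=\Pi_{N^{C_0}}$. We regard $\xi_N$
as a standard Gaussian vector of $\widetilde P_NL^2$. At level $N$ we put
$Q_N=\Pi_N$, and $Q_M=P_M$ for $M>N$.

\item \emph{Norms.} We write $\|f\|_p=\|f\|_{L^p(\Sp)}$ and
$(f,g)=\re\int f\bar g$. The scalar product $\br{f,g}_{(N)}=((N^2+A)f,g)$ has
norm $\|\cdot\|_{(N)}$. The energy is $E(f)=\frac12(Af,f)+\frac14\|f\|_4^4$.
We abbreviate $L^2(J\times\Sp)$ to $L^2(J)$. The symbol $f^\pm$ means $f$ or
$\bar f$, independently at each occurrence.
\end{itemize}

The kernel of $S_L$ is $O(L^2\br{Ld(x,y)}^{-10})$. Since $S_L$ comes from a
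smooth multiplier on $SO(3)$, it is an average of rotations against a measure of
total variation $O(1)$.

If $\beta$ is a bump function, then $\beta(a/L^2,a'/M^2)$ is a superposition of
exponentials $e^{i\rho a}e^{i\rho'a'}$ with total mass $O(1)$. In this way we
replace smooth linear and bilinear multipliers by \emph{shifts} $e^{i\rho A}$,
$\rho\in[0,2\pi]$.

\section{Eigenfunction estimates and probabilistic tools}

\subsection{Eigenfunction estimates}
We recall from \cite{BGT1} that
\begin{equation}\label{str}
\|e^{-itA}P_Mf\|_{L^4(J\times\Sp)}\lesssim\|f\|_2,\qquad |J|\le 1/M .
\end{equation}
Let $\mathsf P_n$ be the Legendre polynomials and
$c(n,n',l)=\frac12\int_{-1}^1\mathsf P_n\mathsf P_{n'}\mathsf P_l$. By the
linearization formula \cite[\S6.8]{AAR}, $c$ vanishes unless $n+n'+l=2g$ is even
and the triangle inequalities hold. In that case
\[
c(n,n',l)=\frac{a_{g-n}a_{g-n'}a_{g-l}}{(2g+1)a_g},\qquad
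a_k=4^{-k}\binom{2k}k\sim\br k^{-1/2}.
\]
Consequently
\begin{equation}\label{3j}
c(n,n',l)\lesssim(\br n\br{n'}\br l\br j)^{-1/2},\qquad
j:=n+n'+l-2\max(n,n',l)\le\min(n,n',l).
\end{equation}
Let $\HS_J(W;L,M)$ be the Hilbert--Schmidt norm of
$f\mapsto\int_Je^{itA}\Pi_M\big(W^\pm(e^{-itA}\Pi_Lf)^\pm\big)dt$, maximized over
the signs. It is symmetric in $L$ and $M$.

\begin{lemma}\label{HS2}
If $L\le M$ and $|J|\le1/M$, then
\[
\HS_J(W;L,M)^2\lesssim L(\log 2M)^C\|W\|^2_{L^2(J;H^{-1/2})}.
\]
\end{lemma}

\begin{proof}
By the addition theorem,
$\|\pi_nW\pi_{n'}\|_{\HS}^2=(2n+1)(2n'+1)\sum_lc(n,n',l)\|\pi_lW\|_2^2$.
By the Plancherel--P\'olya inequality in time, it suffices to show that
\[
\Sigma:=\sum_{|\lambda_n^2\pm\lambda_{n'}^2-\omega|\le M}\br n\br{n'}c(n,n',l)
\lesssim \frac{ML}{\br l}\log 2M
\]
for all $\omega$ and $l$. Here we may assume $n\ge n'$,
$\br n\sim N_1\lesssim M$ and $\br{n'}\sim N_2\lesssim L$.

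If $n'\le n/2$, then $\br l\sim N_1$. For fixed $j$, the pair $(n,n')$ lies on
$O(1)$ lines, along which $\lambda_n^2\pm\lambda_{n'}^2$ has slope $\gtrsim N_1$ in
modulus. Thus \eqref{3j} gives
$\Sigma\lesssim N_2^{1/2}(M/N_1)\sum_{j\lesssim N_2}\br j^{-1/2}\lesssim MN_2/\br l$.

If $n'>n/2$, put $a=n+n'+1\sim N_1$ and $d=n-n'\le l$. The frequency is $ad$, or
$\frac12(a^2+d^2)$ up to a constant, and $j=\min(l-d,a-1-l)$. We need
$\sum\br j^{-1/2}\lesssim M\br l^{-1/2}\log 2M$. For fixed $d$ there are
$O(M/\br d)$ values of $a$, which settles the terms with $j=l-d$. For the other
terms $\br l\sim N_1$. With the sign $-$, there are $O(M/N_1)$ values of $d$ for
each $a$, which suffices. With the sign $+$, cut the frequency window into
$O(M/N_1)$ windows of length $N_1$. In each one, $d$ determines $a$ up to $O(1)$,
and the sum is at most
$C\sum_{d\lesssim N_1}\br{(\omega'-d^2)/N_1}^{-1/2}\lesssim N_1^{1/2}\log 2M$
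for some $\omega'$.
\end{proof}

\begin{lemma}\label{HS3}
Let $e,e',e''$ run over an orthonormal eigenbasis of $\Pi_ML^2$. If $|J|\le1$,
\[
\sum_{e,e',e''}\Big|\int_J\!\int W\,(e^{-itA}e)^\pm(e^{-itA}e')^\pm(e^{-itA}e'')^\pm\Big|^2
\lesssim M^{2+\ep}\|W\|^2_{L^2(J)} .
\]
\end{lemma}

\begin{proof}
We use the addition theorem and Parseval's identity in time. For fixed $l$ and
$\omega$, we must bound the sum of
\[
\br{n_1}\br{n_2}\br{n_3}\sum_r\br r\,c(n_1,n_2,r)\,c(n_3,l,r)
\]
over $n_i\le M$ with $\lambda_{n_1}^2\pm\lambda_{n_2}^2+\lambda_{n_3}^2=\omega$. By
\eqref{3j}, each summand is at most a constant times
\[
(\br{n_1}\br{n_2}\br{n_3})^{1/2}\br l^{-1/2}\sum_{0\le j\le l}\br j^{-1/2}
\sum_\pm\br{\pm n_1\pm n_2\pm n_3\pm l\pm j}^{-1/2}.
\]
Fix the signs and the value of $\pm n_1\pm n_2\pm n_3$. For suitable
$x_i=\pm(2n_i+1)$, both $x_1\pm x_2+x_3$ and $x_1^2\pm x_2^2+x_3^2$ are then
fixed. With the sign $-$ this fixes $(x_1-x_2)(x_3-x_2)$. With the sign $+$ it
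fixes $p^2+pq+q^2$, where $p=x_1-x_2$ and $q=x_2-x_3$. By the divisor bound there
are $O(M^\ep)$ triples, apart from those with the sign $-$ and
$n_2\in\{n_1,n_3\}$. Their total contribution is $O(M^{3/2}M^{1/2+\ep})$.

In the remaining case we may assume $n_1=n_2$ by symmetry, and $\omega$
determines $n_3$. If the signs of $n_1$ and $n_2$ agree, the sum over $n_1$ gives
$O(M^2)$. Otherwise we get $O(M^2\log 2M)$, because
\[
\br{n_3}^{1/2}\br l^{-1/2}\sum_{j\le l}\br j^{-1/2}\br{n_3\pm l\pm j}^{-1/2}\lesssim\log 2M .
\qedhere
\]
\end{proof}

\subsection{Gaussian tools}
Let $\gamma$ be a standard Gaussian vector in a Euclidean space. Besides the
Poincar\'e inequality and the contraction principle, we use three facts
\cite{LT,Tr}.
\begin{enumerate}
\item[(G1)] If $q$ is the norm of a vector-valued polynomial of degree at most
$3$, then $\mathbb P(q(\gamma)>\lambda\|q\|_{L^2})\le Ce^{-c\lambda^{2/3}}$.
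\item[(G2)] If $\mathbb P(\gamma\in\mathcal G)\ge\frac12$, then
$\mathbb P(\operatorname{dist}(\gamma,\mathcal G)>r)\le e^{-cr^2}$.
\item[(G3)] Let $B_\gamma$ be a bilinear form on Hilbert spaces of dimension at
most $n$, depending linearly on $\gamma$. Then
\[
\E\|B_\gamma\|^2\lesssim\log(2n)\sup_{\|y\|=\|z\|=1}
\E\big(\|B_\gamma(y,\cdot)\|^2+\|B_\gamma(\cdot,z)\|^2\big).
\]
\end{enumerate}
The next lemma reduces Gaussian bounds for seminorms to linear inequalities.

\begin{lemma}\label{chain}
Fix $C'$. There is a countable set of labels $\ell$ with weights
$\w_\ell\ge\log N$ such that $\sum e^{-\w_\ell}\le N^{-C'}$ and the following
holds. Given at most $N^{C'}$ seminorms $p$ and a contraction $R$, one can attach
to each label a vector, also written $\ell$, with $\|\ell\|\le1$, such that
\[
p(x)\lesssim(\log N)^2\Big(\sup_\ell\frac{|\br{x,\ell}|}{\sqrt{\w_\ell}}+\frac{\|x\|}N\Big)\E p(\gamma).
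\]
Moreover, $R\ell$ belongs to the family, with weight $\w_\ell+1$.
\end{lemma}

\begin{proof}
Normalize $\E p(\gamma)=1$, and write $p=\sup_{a\in B}\br{\cdot,a}$. The set $B$
has radius $O(1)$. By Sudakov's inequality \cite{LT}, it has $2^{-j}$-nets of
cardinality at most $\exp(C4^j)$. Hence each $a\in B$ is, up to $O(1/N)$, a sum
over $0\le j\le\log_2N$ of vectors of length $O(2^{-j})$ taken from sets of
cardinality at most $\exp(C4^j)$. Multiply these vectors by $c2^jR^q$, $q\ge0$,
and give the results the weight $C''(4^j+\log N)+q$ with $C''$ large.
\end{proof}

\section{Functional spaces and relative energy}

All functions of time are right-continuous with left limits. We write
$\tilde y(t)=e^{itA}y(t)$, and denote by $\TV(y)$ the total variation of
$\tilde y$ in $L^2$. We set
\[
\|y\|_{V^2(I)}^2=\sup_I\|y\|_2^2+\sup_{t_0<\dots<t_n\in I}\sum_i\|\tilde y(t_{i+1})-\tilde y(t_i)\|_2^2 .
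\]
The following lemma is a form of \cite[Proposition 2.20]{HHK}. It also holds for
$\ell^2$-valued functions.

\begin{lemma}\label{V2}
There are nested partitions $\mathcal P_j$ of $I$ into $O(4^j)$ intervals, on
each of which $\tilde y$ oscillates by at most $2^{-j}\|y\|_{V^2(I)}$. Suppose
that $|I|\le1$, $|W|\le Q$, and $\|We^{-itA}g\|_{L^2(I)}\le a\|g\|_2$ on a subspace
containing the values of $\tilde y$. Then
\[
\|Wy\|_{L^2(I)}\lesssim a\log(2+Q/a)\|y\|_{V^2(I)}.
\]
\end{lemma}

\begin{proof}
Stopping times give the partitions. The difference of two consecutive step
approximations of $\tilde y$ contributes $O(a\|y\|_{V^2})$. Stop when
$2^{-j}Q\le a$.
\end{proof}

For two functions $b$ and $w=b+k$, define the relative energy
\[
H_N=\tfrac12\|k\|_{(N)}^2+\tfrac14\|w\|_4^4-\tfrac14\|b\|_4^4-(F(b),k).
\]
By convexity, $H_N\ge\frac12\|k\|_{(N)}^2$.

\begin{lemma}\label{relen}
Let $\Pi$ be a spectral projector or the identity. Suppose that $b$ and $w$ lie
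in its range and solve $i\partial_tz=Az+\Pi F(z)-\mu z+f_z$, for $z=b,w$. Then
\begin{multline}\label{dH}
\dot H_N=\int\Big(\partial_t|b|^2\,|k|^2+\tfrac12\re\big(\partial_t(b^2)\bar k^2\big)\Big)
+(F(k),\partial_tb)\\
+(N^2+\mu)\im\int\big(b^2\bar k^2+|k|^2b\bar k\big)
-\big((N^2+A)k+F(w)-F(b),\,i(f_w-f_b)\big).
\end{multline}
\end{lemma}

\begin{proof}
Let $G=(N^2+A)k+F(w)-F(b)$. Then
$\dot H_N=(G,\partial_tk)+(2b|k|^2+\bar bk^2+F(k),\partial_tb)$. Insert
$i\partial_tk=\Pi G-(N^2+\mu)k+f_w-f_b$.
\end{proof}

\section{Key bootstrap steps}

\subsection{Construction of the objects}\label{s:constr}
Fix an integer $C_1$ much larger than $C_0$. At level $N$, times in $[0,T]$ and
shifts are taken in the grid $N^{-C_1}\mathbb N$. A \emph{code} of level $N$ is a
finite sequence of symbols $(t,\ell,\pm)$, with nondecreasing grid times $t$ and
labels $\ell$ from Lemma~\ref{chain}, whose total weight $\sum\w_\ell$ is at most
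$D_N$. We take $C'$ so large that the sum of $e^{-\w_\ell}$ over all symbols is
at most $\frac12$. There are then at most $2e^{D_N}$ codes.

We first define $b_N$ and $Z_N$ for \emph{arbitrary} codes of the levels up to
$N$, by induction on $N$. We write
\[
Y_L=\sum_{N_0\le M<L}Z_M,\qquad h_N=b_N-Y_N .
\]

\smallskip
\noindent\textbf{Quantities to be controlled.}
The \emph{currents} of level $N$ are the vector fields
\[
\mathbf j=h_N^\pm\nabla(1-\Pi_{L_N})h_N^\pm\qquad\text{and}\qquad
\mathbf j=Y_L^\pm\nabla h_N^\pm\quad(L\le N).
\]
Let $Z_L'$ denote $Z_L$ or $L^{-2}AZ_L$. The \emph{Gaussian products} of level
$L_\Theta=L$ are
\[
\Theta=(Z_L')^\pm h_L^\pm\qquad\text{and}\qquad\Theta=(Z_L')^\pm(Z_{L'}')^\pm\quad(L'\le L).
\]
When $L'=L$ we subtract the constant Gaussian mean. For a field $x(t)$, set
\[
\mathcal B(W,x;J,L)=\Big\|\int_Je^{itA}\Pi_L(Wx^\pm)\,dt\Big\|_2 .
\]
Suppose now that $x$ has frequency $\sim L_0$. Let $L_1\le L_2$, $M=\max(L_0,L_2)$,
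and $h'=S_{L'}h_N$ with $L'\le L_1/16$. We set
\[
\mathcal T(x;J)=\sup\Big|\int_J\!\int (h')^\pm x^\pm(e^{-itA}y)^\pm(e^{-itA}z)^\pm\Big|,
\]
where $y=P_{L_1}y$ and $z=P_{L_2}z$ range over the unit balls of the norm
\begin{equation}\label{tn}
\tn y^2=\|y\|_2^2+\frac M{\min(L_0,L_1)}\|h'e^{-itA}y\|_{L^2(J)}^2 .
\end{equation}
The \emph{list} of level $N$ consists of $\|x(t)\|_\infty$, $\mathcal B(W,x;J,L)$
and $\mathcal T(x;J)$, for all values of the parameters. Here $W$ is the divergence
of a current of level $N$ or $N_0$, or a Gaussian product of level less than $N$.

\smallskip
\noindent\textbf{Step 1: The background.}
Let $t$ be a grid time. Evaluate the list, with $J\subset[0,t]$, at
$x(t')=e^{i(\rho-t')A}Q(N^2+A)^jf$, where $Q\in\{\Pi_L,P_L\}$ and $j\in\{0,1\}$.
This gives polynomially many seminorms of $f\in\Pi^NL^2$. Apply
Lemma~\ref{chain} to them, with the scalar product $\br{\cdot,\cdot}_{(N)}$ and
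$R=A(N^2+A)^{-1}$. The resulting vectors $\ell=\ell(t)$ depend only on the lower
levels and on $b_N|_{[0,t)}$. We can therefore define $b_N$ by
\begin{equation}\label{bN}
i\partial_tb_N=Ab_N+\Pi^NF(b_N)-\mu_Nb_N,\qquad b_N(0^-)=\phi_{<N},
\end{equation}
together with the rule that each symbol $(t,\ell,\pm)$ of the code adds
$N^{-s}c$ to $b_N$ at time $t$, where
\begin{equation}\label{jump}
c=\pm\tfrac12N^\ep\sqrt{\w_\ell}\;\ell(t).
\end{equation}
For fixed codes, $b_N$ depends only on $(\xi_M)_{M<N}$.

\smallskip
\noindent\textbf{Step 2: The colored term.}
For $G\in\widetilde P_NL^2$, let $\zeta_N(t)=U(t)G$ solve
\[
i\partial_t\zeta_N=A\zeta_N+\widetilde P_N(V\zeta_N),\qquad V=2|b_N|^2-\mu_N,\qquad\zeta_N(0)=G,
\]
and put $Z_N=\chi_N\zeta_N$. The operator $U(t)$ is unitary. Define
$f_N=f_N^{\rm l}+f_N^{\rm nl}$ by
\begin{align*}
f_N^{\rm l}&=2|b_N|^2Z_N-2\chi_N(|b_N|^2\zeta_N)+b_N^2\bar Z_N,\\
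f_N^{\rm nl}&=2b_N(|Z_N|^2-\sigma_N)+\bar b_NZ_N^2+(|Z_N|^2-2\sigma_N)Z_N .
\end{align*}

\smallskip
\noindent\textbf{Step 3: Choice of $G$.}
The following functions of $G$ are called \emph{tests}:
\begin{itemize}
\item the list of level $N$, evaluated at $x=e^{i\rho A}\zeta_N$;
\item $\|\Pi_Lf_N(t)\|_2$ and $\|\int_Je^{itA}\Pi_{16N}f_N^{\rm nl}dt\|_2$;
\item the moduli of the four scalars \eqref{scalars}, which involve only the
levels up to $N$;
\item $\HS_J(\Theta;L,L)$ for the Gaussian products of level $N$, for every dyadic
$\Lambda\ge\max(N,L)$ and every $J$ with endpoints in $\Lambda^{-C_1}\mathbb N$.
\end{itemize}
In the first three cases put $\Lambda=N$. Let $\mathcal G$ be the closed set of
those $G$ for which $q(G)\le\Lambda^\ep\|q\|_{L^2}$ for every test $q$, and
\begin{equation}\label{lin}
|\br{Z_N(t),\ell(t)}_{(L)}|\le CN^{-s}(\w_\ell+\log N)^{1/2}
\end{equation}
for all the vectors $\ell(t)$ of all levels $L\le N$. Here the $L^2$ norm is taken
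for a standard Gaussian $G$, with $b_N$ and the lower levels fixed. The left side
of \eqref{lin} has $L^2$ norm $O(N^{-s})$. By (G1) and the bound on
$\sum e^{-\w_\ell}$, the set $\mathcal G$ has measure at least $\frac12$. We take
$G=G_N$ to be a point of $\mathcal G$ nearest to $\xi_N$. All these
finite-dimensional choices can be made measurably.

There are at most $e^{CD_N}$ choices of the codes up to level $N$. For each
choice, $\mathcal G$ is independent of $\xi_N$. By (G2), outside an event of
probability $e^{-c(\log N_0)^2}$, we therefore have
\begin{equation}\label{event}
\|\xi_N-G_N\|_2^2\lesssim D_N,\qquad \|\phi_{<N}\|_2\le\log K,\qquad
\|\phi_{<N_0}\|_{H^1}\le KN_0^{-s/4}
\end{equation}
for all $N\ge N_0$ and \emph{all codes simultaneously}. This event does not
depend on $N_*$. We work on it from now on.

\smallskip
\noindent\textbf{Step 4: The true codes.}
We now choose the codes from $u$, in increasing order of the levels. At a grid
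time of level $N$, compute
\[
\rr=\max_\ell\,\w_\ell^{-1/2}|\br{N^s(u-b_N),\ell}_{(N)}| .
\]
If $\rr>N^\ep$, append the maximizing label, with the sign of the scalar product,
and make the correction \eqref{jump}. Repeat until $\rr\le N^\ep$. If a symbol
would bring the total weight above $D_N$, we say that the code \emph{overflows},
and we make no further correction at this level.

\subsection{Equations for the remainders}
Set
\[
v_N=u-\sum_{M\ge N}Z_M=v+Y_N,\qquad k_N=\Pi^Nv_N-b_N=\Pi^Nv-h_N,\qquad\kappa_N=N^sk_N .
\]
A telescoping sum gives
\begin{gather}
i\partial_tv_N=Av_N+F(v_N)-\mu_Nv_N+\sum_{M\ge N}\ff_M,\label{vN}\\
\ff_M=F(v_M+Z_M)-F(v_M)-2\sigma_M(v_M+Z_M)-2\chi_M(|b_M|^2\zeta_M).\notag
\end{gather}
Replacing $v_M$ by $b_M$ in $\ff_M$ gives $f_M$. Note that $v=v_{N_0}$ is
continuous in time.

Let $H_N$ be the relative energy of the pair $(b_N,\Pi^Nv_N)$. For the lowest
level we write
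\[
h=b_{N_0},\qquad\dot h=-i\Pi^{N_0}(Ah+F(h)),\qquad\mathcal E=E(h)+(i\dot h,u-h).
\]
Dots on $H_N$ and $\mathcal E$ denote derivatives between the corrections.

\subsection{Key estimates}

\begin{definition}
The statement $\mathrm{Boot}$ holds at time $t$ if no code has overflowed up to
time $t$, and
\[
\|v(t)\|_{H^1}\le K,\qquad\|v(t)\|_{H^{1+\delta}}\le K^{20},\qquad
\|\kappa_N(t)\|_{(N)}\le K_N\ \text{ at all levels}.
\]
\end{definition}

\begin{proposition}\label{key}
$\mathrm{Boot}$ holds on $[0,T]$.
\end{proposition}

Assume from now on that $\mathrm{Boot}$ holds on $[0,t_*)$, where
$0\le t_*\le T$. We first record some immediate consequences.

The tail $(1-\Pi^N)v$ is $O(N^{-480})$ in the algebra $H^{1+\delta/2}$. Replacing
$v_N$ by $\Pi^Nv_N$ in $F(v_N)$ or in $\ff_N$ thus produces an error
$O(N^{-100})$ in that space. Between corrections, all objects of level $N$ are
Lipschitz in time, with a constant that is a power of $N$ independent of $C_1$.
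Bounds on the grid therefore extend to all times, intervals and shifts, with an
error that is an arbitrarily large negative power of $N$. We omit both kinds of
errors.

The tests give $\|e^{i\rho A}\zeta_N\|_\infty\la N$. Together with mass
conservation and the Brezis--Gallou\"et inequality, this yields
\begin{equation}\label{basic0}
\|Z_N'\|_\infty\la N^{-s},\qquad\|v\|_2\lesssim\log K,\qquad\|v\|_\infty\lesssim K\log K .
\end{equation}
The next three propositions are proved in Sections~\ref{s:random}
and~\ref{s:multi}. They hold for $t<t_*$.

\begin{proposition}\label{pA}
The function $\Gamma_N(t)=-i\int_0^te^{-i(t-t')A}\ff_N\,dt'$ satisfies
\[
\|\Gamma_N\|_{(N)}+\|\Gamma_N\|_\infty\lesssim K^2N^{-s/2}.
\]
\end{proposition}

\begin{proposition}\label{pB}
We have $N^{2s}\big|\int_0^t\dot H_N\big|\la K_N^2N^{-\eta/2}$.
\end{proposition}

\begin{proposition}\label{pC}
We have $\big|\int_0^t\dot{\mathcal E}\big|+|\mathcal E(t)-E(h(t))|\lesssim K^2N_0^{-s/2}$.
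\end{proposition}

\subsection{Proof of Proposition \ref{key} from the key estimates}
We show that $\mathrm{Boot}$ holds at $t_*$ with strictly better bounds. Since
there are finitely many levels and grid times, the proposition follows by
continuity.

We have $v_N(0)=\phi_{<N}+\sum_{M\ge N}\chi_M(\xi_M-G_M)$. Hence \eqref{event}
gives
\begin{equation}\label{init}
\|v(0)\|_{H^1}\lesssim KN_0^{-s/4},\quad\|v(0)\|_{H^{1+\delta}}\lesssim K^2,\quad
N^{2s}H_N(0^-)\lesssim\|\kappa_N(0^-)\|_{(N)}^2\lesssim D_N .
\end{equation}
For the last bound we used that the potential part of $H_N$ is
$O(\|v_N\|_\infty^2\|k_N\|_2^2+\|k_N\|_4^4)$.

\smallskip
\noindent\textbf{Step 1: The corrections.}
Consider a correction of level $N$ at a time $t\le t_*$, or one that is refused
because of overflow. Let $\w$ be its weight, and suppose that
$\|\kappa_N\|_{(N)}\le K_N$ just before it. Summing \eqref{lin} over the levels
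$M\ge N$, we obtain for every $\ell$
\[
|\br{N^s(u-b_N)-\kappa_N,\ell}_{(N)}|\lesssim\sqrt{\w_\ell}.
\]
Since $\rr>N^\ep$, it follows that
\[
\|\kappa_N-c\|_{(N)}^2\le\|\kappa_N\|_{(N)}^2-\tfrac12\rr N^\ep\w .
\]
Lemma~\ref{chain} gives $\|\kappa_N\|_\infty\la\rr$, and
$\|c\|_\infty\la\|c\|_{(N)}$ by Bernstein's inequality. The derivative of the
potential part of $H_N$ with respect to $b$, in the direction $c$, is
$-(F'(b)c,k)$. Also $\|b^2\|_2\la K$ along the jump. So the potential part of
$N^{2s}H_N$ changes by $\la(K/N)\rr N^\ep\w$, which is negligible. Thus
$N^{2s}H_N$ decreases by at least $\frac18\rr N^\ep\w$.

By Proposition~\ref{pB}, \eqref{init} and induction on the corrections,
\begin{equation}\label{count}
\|\kappa_N(t)\|_{(N)}^2+\sum_{\text{corrections}}\rr N^\ep\w\lesssim D_N,\qquad t\le t_* .
\end{equation}
This improves the bound on $\kappa_N$. The total weight, including that of a
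refused correction, is $O(N^{-2\ep}D_N)$. Hence there is no overflow.

\smallskip
\noindent\textbf{Step 2: The energy.}
For fixed $u$, the derivative of $\mathcal E$ with respect to $h$ in the direction
$c$ is
\[
\br{Rc,u-h}_{(N_0)}+(F'(h)c,\Pi^{N_0}(u-h)).
\]
Since $R\ell$ belongs to the family, the bounds of Step 1 show that a correction
changes $\mathcal E$ by $O(N_0^{-2s}\rr N_0^\ep\w)$. By \eqref{count}, these changes
add up to $O(N_0^{-2s}D_{N_0})$. Moreover $E(h(0))=o(K^2)$ by \eqref{init} and
\eqref{count}. Proposition~\ref{pC} now gives $E(h(t))=o(K^2)$. The equation is
defocusing, so $\|v\|_{H^1}=o(K)$ on $[0,t_*]$.

\smallskip
\noindent\textbf{Step 3: The $H^{1+\delta}$ norm.}
Fix any dyadic $N\ge N_0$. If $N\ge N_*$, we understand $v_N=u$ and
$\mu_N=\mu_{N_*}$. The function $b=v_N-\sum_{M\ge N}\Gamma_M$ solves
$i\partial_tb=Ab+F(b)-\mu_Nb+r$. By Proposition~\ref{pA}, \eqref{basic0} and
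$\|\nabla Y_N\|_\infty\lesssim N$,
\[
\|r\|_{H^1}\lesssim K^6N^{-s/2},\qquad\|b\|_{H^1}+\|b\|_\infty\lesssim N^2 .
\]
Apply \eqref{str} on intervals of length $1/L$, and then Bernstein's inequality.
This gives $\|P_Lb\|_{L^4_tL^\infty_x}\lesssim N^7L^{-1/4}$.

Let $\mathcal R$ be a rotation of angle at most $N^{-120}$, and put
$k=b\circ\mathcal R-b$. Then $\|k\|_{L^1_tL^\infty_x}\lesssim N^{-22}$ and
$\|k\|_2\lesssim N^{-118}$. By \eqref{event},
$\|k(0)\|_{H^1}\lesssim KN^{-s/2}$. Apply Lemma~\ref{relen} with
$\Pi=\mathrm{Id}$. The first line of \eqref{dH} is at most
\[
\|2b|k|^2+\bar bk^2+F(k)\|_{H^1}\|\partial_tb\|_{H^{-1}}\lesssim N^{10}\|k\|_\infty .
\]
The second line is $O(N^{-50}+\|k\|_{H^1}\|r\|_{H^1})$. Hence
$\|k\|_{H^1}\lesssim K^7N^{-s/2}$, and the same bound holds for
$v\circ\mathcal R-v$. Since $N$ is arbitrary, $v$ has $H^1$ modulus of continuity
$O(K^7|\mathcal R|^{s/240})$. Therefore $\|v\|_{H^{1+\delta}}\lesssim K^7$.
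\qed

\subsection{Proof of the main theorems}
Theorem~\ref{quant} follows from Proposition~\ref{key} and \eqref{basic0}.

On its event, the solutions with data $\phi_{<N_*}$ are $O(N_0^{20})$ in $C^\delta$
on $[0,N_0^\ep]$, uniformly in $N_*$. Any two solutions satisfy
\begin{equation}\label{gron}
\|u(t)-u'(t)\|_2\le\|u(0)-u'(0)\|_2\exp\Big(C\int_0^t\big(\|u\|_\infty^2+\|u'\|_\infty^2\big)\Big).
\end{equation}
So the sequence converges in $C_tL^2_x$. The estimate
$\|F(u)\|_{H^\sigma}\lesssim\|u\|_\infty^2\|u\|_{H^\sigma}$ bounds it in $H^\sigma$ for
$0\le\sigma<\alpha-1$. By interpolation it converges in $C_t(H^\sigma\cap C^0)$.

The Borel--Cantelli lemma in $N_0$ gives a global solution with the stated
polynomial bound. Negative times follow by conjugation, and uniqueness follows
from \eqref{gron}. Finally, $S_N\phi_\alpha$ has the law of $\phi_{<2N}$. The
corresponding solutions are therefore bounded in probability in
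$L^\infty_tC^\delta_x$, uniformly in $N$. They converge to $u$ by \eqref{gron} and
interpolation.
\qed

\section{A deterministic bilinear estimate}

\begin{proposition}\label{bil}
Let $v$ be a regular solution of $i\partial_tv=Av+F(v)+f$ with
\[
\|v\|_2\lesssim\log K,\qquad\|v\|_{H^1}+\|f\|_2\lesssim K,\qquad\|v\|_\infty\lesssim K\log K .
\]
If $K$ is large, $M\ge K^{1+\ep}$ and $|I|\le1/M$, then
\[
\|v\,e^{-itA}P_Mg\|_{L^2(I)}\lesssim M^\ep(K/M)^{1/2}\|g\|_2,\qquad
\|P_Mv\|_{V^2(I)}\lesssim K/M .
\]
\end{proposition}

\begin{proof}
For dyadic $\lambda\ge K$ set $v^\lambda=(1-S_\lambda)v$. Write
$g(t)=e^{-itA}P_Mg$, with $\|g\|_2=1$.

\smallskip
\noindent\textbf{Step 1: The low frequencies.}
We claim that there is a measure $\mathfrak m$ on $SO(3)$ of mass $O(1)$,
depending only on $\lambda$, such that for $M\ge C\lambda$ and $|I|\le1/M$,
\begin{equation}\label{slab}
\|(S_\lambda v)g\|_{L^2(I)}^2\lesssim\frac\lambda M\Big(\log^2K+\int_Ie\Big),\qquad
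e(t)=\int\|(v\circ\mathcal R)\,v^\lambda\|_2^2\,d\mathfrak m(\mathcal R).
\end{equation}

The angular momenta $\mathsf D_i$ satisfy $\sum\mathsf D_i^2=-\Delta$. Hence
$\sum_i\mathbf 1_{|\mathsf D_i|\ge M/10}\ge c$ on the range of $P_M$. We may thus
assume that, in some spherical coordinates $(\vartheta,\theta)$, the frequencies
of $g$ in the longitude $\theta$ lie in $[M/10,M]$. Along a meridian, a normalized
harmonic of degree $n$ and order $k$ is a trigonometric polynomial of degree $n$
that vanishes to order $k$ at the poles. By Bernstein's inequality it is at most
$\sqrt{2n+1}\,(n\vartheta)^k/k!$, and likewise near the other pole. So $g$ is
exponentially small where $\sin\vartheta\le1/100$.

Let $\psi(\vartheta)\ge0$ vanish near the poles and equal $1$ where
$\sin\vartheta\ge1/200$. Let $p$ be the Dirichlet kernel of degree $\lambda$,
normalized so that $p^2$ has mean $1$. Let $\varphi$ be the odd periodic primitive
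of $p^2-1$, so that $|\varphi|\lesssim1$. Put $B_r=m(i\partial_\theta/r)$ and
$a=B_{20\lambda}v$, and consider
\[
\mathcal I(t)=\iint\varphi(\theta-\theta'-\theta_0)\,\psi(x)\psi(x')|g(x)|^2|a(x')|^2\,dx\,dx' .
\]
Since $p$ is real, $p^2\im(\bar g\partial_\theta g)=\im(\overline{pg}\,\partial_\theta(pg))$.
On each parallel, and for any translate of $p$, we deduce
\[
\int p^2\im(\bar g\partial_\theta g)\ge cM\int p^2|g|^2,\qquad
\Big|\int p^2\im(\bar a\partial_\theta a)\Big|\lesssim\lambda\int p^2|a|^2 .
\]
Local conservation of mass then gives
\[
\dot{\mathcal I}\ge cM\iint p^2(\theta-\theta'-\theta_0)\psi(x)\psi(x')|g(x)|^2|a(x')|^2
-CM\log^2K-2\Big|\im\int\Phi\,\bar a\,B_{20\lambda}F(v)\Big| .
\]
Here $\Phi$ is real and bounded, with angular frequencies at most $2\lambda$.

From the last term subtract $\im\int\Phi|v|^4=0$, and expand
$v=B_{2\lambda}v+(1-B_{2\lambda})v^\lambda$. In the terms with at most one factor of
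the second kind, both operators $B_{20\lambda}$ act as the identity, so these terms
cancel. Each $B_r$ is an average of rotations. The remaining terms are therefore
$O(e(t))$ by Cauchy--Schwarz.

Integrate over $I$, using $|\mathcal I|\lesssim\log^2K$. Finally
$S_\lambda v=S_\lambda a$, so for $\sin\vartheta\ge1/100$,
\[
|S_\lambda v(x)|^2\lesssim\lambda^{-7}+\lambda\sum_j\br j^{-10}
\int p^2(\theta-\theta'-j/\lambda)\psi(x')|a(x')|^2dx' .
\]
This proves \eqref{slab}.

\smallskip
\noindent\textbf{Step 2: Iteration in frequency.}
Let $\mathsf B(\lambda)$ be the supremum of
$\|(v\circ\mathcal R)v^\lambda\|^2_{L^2(I)}$ over all rotations and all
$|I|\le1/\lambda$. Trivially $\mathsf B(\lambda)\le K^3$. Put $\ep'=\ep^2/100$, and
round frequencies to dyadic numbers. For $K^{1+\ep/2}\le\lambda\le K^{1+\ep}$ we
claim that
\begin{equation}\label{iter}
\mathsf B(\lambda K^{\ep'})\lesssim K^{-\ep}\big(1+K^{\ep'}\mathsf B(\lambda)\big).
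\end{equation}

Cut an interval of length at most $1/\lambda$ into
$O(1+K^{\ep'}\mathsf B(\lambda))$ intervals $J$ such that
$\int_J(e+\|v^\lambda\|_4^4)\le K^{-\ep'}$. Fix one of them. Let
$M\ge\lambda K^{\ep'/2}$, and let $I\subset J$ have length at most $1/M$. By
\eqref{slab} and \eqref{str},
\[
\|vg\|_{L^2(I)}\le a_0:=K^{-\ep'/5}.
\]
The same bound holds for rotations of $v$.

Let $\beta(M)$ be the supremum of $\|(v\circ\mathcal R)v^M\|_{L^2(I)}$ over
$\mathcal R$ and over $I\subset J$ with $|I|\le1/M$. Since $P_MF(S_{M/16}v)=0$,
duality gives
\begin{equation}\label{xM}
\|P_Mv\|_{V^2(I)}\lesssim K/M+a_0\,\beta(M/16).
\end{equation}
By Lemma~\ref{V2},
\[
\beta(M)\lesssim a_0\log K\sum_{M'\ge M}(M'/M)^{1/2}\big(K/M'+a_0\beta(M'/16)\big).
\]
Thus $y(M)=\sup_{M'\ge M}M'\beta(M')/K$ satisfies $y(M)\le1+a_0y(M/16)$. Trivially
$y\le K$. After $O(1/\ep')$ iterations we get $y(M)\le3$ for
$M\ge\lambda K^{\ep'}$. Summing over the intervals $J$ proves \eqref{iter}.

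\smallskip
\noindent\textbf{Step 3: Conclusion.}
Start from $K^{1+\ep/2}$ and apply \eqref{iter} at most $5/\ep$ times. We reach
$\lambda\le K^{1+2\ep/3}$ with $\mathsf B(\lambda)\lesssim K^{-\ep}$. For this
$\lambda$, Step 2 needs no subdivision. With $\lambda'=16\lambda K^{\ep'}$, it gives
$\mathsf B(\lambda')\lesssim1$, and \eqref{xM} gives the $V^2$ bound for all
$M\ge\lambda'$.

Estimate $(S_{\lambda'}v)g$ by \eqref{slab}. Consider two free waves of
frequencies $L_1\le L_2$ on an interval of length $1/L_2$. Their product has $L^2$
norm $O((L_1/L_2)^{1/2}\log^CL_2)$. This is \eqref{str} if $L_1\sim L_2$, and
follows from Lemma~\ref{HS2} by duality otherwise. By Lemma~\ref{V2},
\[
\sum_{L\ge\lambda'}\|(P_Lv^{\lambda'})g\|_{L^2(I)}
\lesssim\sum_{L\ge\lambda'}\min(1,L/M)^{1/2}\frac KL\log^C(LM)
\lesssim M^\ep(K/M)^{1/2}.\qedhere
\]
\end{proof}

\section{Estimates for the random objects and the remainders}\label{s:random}

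In this section and the next, all times lie in $[0,t_*)$.

\subsection{Pointwise bounds}
There is no overflow, so $\rr\le N^\ep$ after the corrections at each grid time.
By \eqref{lin} and Lemma~\ref{chain}, every seminorm $p$ of Step 1 in
Section~\ref{s:constr} satisfies
\begin{equation}\label{flat}
p(\kappa_N(t))\la\E\,p\big((N^2+A)^{-1/2}\Pi^N\xi\big),
\end{equation}
where $\xi$ is a white noise. In particular,
$\|e^{i\rho A}\Pi_L\kappa_N\|_\infty\la\min(1,L/N)$. With \eqref{basic0} and the
Gagliardo--Nirenberg inequality, we obtain
\begin{equation}\label{basic}
\begin{gathered}
\|b_N\|_2\la1,\qquad\|h_N\|_{H^1}+\|b_N\|_\infty+\|b_N^2\|_2\la K,\qquad\|F(b_N)\|_2\la K^2,\\
\|(i\partial_t-A)\zeta_N\|_2\la KN,\qquad
\|h_N-h_L\|_{(L)}\lesssim KL^{-s+\eta}\quad(N_0\le L\le N).
\end{gathered}
\end{equation}

Write $\ff_N=f_N+g_N$. Up to conjugations, $g_N$ is a combination of
\begin{equation}\label{gN}
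h_Nk_NZ_N,\qquad Y_Nk_NZ_N,\qquad k_N^2Z_N,\qquad k_NZ_N^2,\qquad\sigma_Nk_N .
\end{equation}
Therefore $\|g_N\|_1\la N^{-2s}K_N/N$, $\|g_N\|_2\la N^{-2s}$ and
$\|g_N\|_{(N)}\la N^{-2s}KK_N$.

For Gaussian $G$, the function $f_N(t)$ is centered. The Poincar\'e inequality
and $\|\Pi_LW\|_{\HS}\lesssim L\|W\|_2$ give $\E\|\Pi_Lf_N\|_2^2\la K^2L^2N^{-2-2s}$.
We use the corresponding test for $f_N$ and Bernstein's inequality for $g_N$ when
$L\le N$, and \eqref{basic} when $L>N$. This gives
\begin{equation}\label{fL2}
\|\Pi_L\ff_N\|_2\la KN^{-s}\min(1,L/N).
\end{equation}
Thus Proposition~\ref{bil} applies to $v$. The functions $h_N$ and $b_N$ differ
from $v$ by bounded functions. For $W\in\{h_N,b_N,S_{L'}h_N\}$ we deduce
\begin{equation}\label{kato}
\|We^{-itA}P_Lg\|_{L^2(I)}\la(K/L)^{1/2}\|g\|_2,\qquad L\ge L_N,\quad|I|\le1/L .
\end{equation}

\subsection{Time-averaged bounds}
We borrow the names (C) and (D) from \cite{BCST}, with adapted meanings.

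\begin{definition}
At level $N$, a field of \emph{type} $\mathrm{(C)}$ is
$x=N^{-1}e^{i\rho A}\zeta_N$; its frequency is $N$. A \emph{block} of frequency
$L\ge L_N$ is $y=\max(1,N/L)e^{i\rho A}Q\kappa_N$, where either $Q=P_L$, or
$Q=\Pi_L$ and $L\le N$.
\end{definition}

\begin{lemma}\label{avg}
Let $x$ be of type $\mathrm{(C)}$, or let $x(t')=e^{-i(t'-t)A}y(t)$, where $y$ is a
block and $t\ge\sup J$. Let $L$ be its frequency. For the quantities in the list
of level $N$,
\begin{align}
\mathcal B(\dv\mathbf j,x;J,L')&\la L^{-1}(LL')^{1/2}\|\mathbf j\|_{L^2(J)}
&&\text{if }|J|\le1/\max(L,L'),\label{Bj}\\
\mathcal B(\Theta,x;J,L')&\la L^{-1}|J|^{1/2}\max(L,L',L_\Theta)/L_\Theta
&&\text{if }|J|\le K^{-2},\label{Bt}\\
\mathcal T(x;J)&\la1/M&&\text{if }|J|\le1/M.\label{Tb}
\end{align}
Moreover, $\|\int_Je^{itA}\Pi_{16N}f_N^{\rm nl}dt\|_{(N)}\la N^{-2s}|J|^{1/2}$ if
$|J|\le K^{-2}$.
\end{lemma}

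\begin{proof}
By the tests and \eqref{flat}, it suffices to bound Gaussian averages. For
blocks, the contraction principle replaces $y(t)$ by $L^{-1}Q\xi$.

\emph{Comparison with the free flow.} Let $|J|\le1/N$. By \eqref{kato},
\[
\||V|^{1/2}e^{-itA}\widetilde P_Ng\|_{L^2(J)}\le a\|g\|_2,\qquad a=N^{-s/5}.
\]
By duality and Lemma~\ref{V2}, the quantity $X=\||V|^{1/2}Ug\|_{L^2(J)}$ satisfies
$X\lesssim a\log N(\|g\|_2+aX)$. Hence $X\le\|g\|_2$. This is Kato's smoothing
argument \cite{Ka}.

Let $f$ take values in $\ell^2(\widetilde P_NL^2)$, and set
$z(t)=\int_{\inf J}^te^{-i(t-t')A}f\,dt'$. Integrate by parts, using
$\partial_t(U^*e^{-itA})=iU^*\widetilde P_NVe^{-itA}$. With Lemma~\ref{V2} this gives
$\|\int_JU^*f\|\lesssim\|z\|_{V^2(J)}$. The bound of Lemma~\ref{HS2} is additive in
$J$, so it also controls the $V^2$ norm. For every fixed $W$ we conclude that
\begin{equation}\label{EB}
\E\,\mathcal B(W,x;J,L')^2\la L^{-2}\min(L,L')\|W\|_{L^2(J;H^{-1/2})}^2,
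\qquad|J|\le1/\max(L,L').
\end{equation}
For the free wave with data $L^{-1}Q\xi$, this is Lemma~\ref{HS2} itself. Only the
frequencies $O(\max(L,L'))$ of $W$ contribute, so \eqref{Bj} follows.

\emph{Proof of \eqref{Tb}.} Apply (G3) with the norms \eqref{tn}, and \eqref{EB}
with $W=(h')^\pm(e^{-itA}y)^\pm$. This product has the same frequency as $y$.
With $L_*=\min(L_0,L_1)$ we get
\[
\E\,\mathcal T^2\la\frac{L_*}{L_0^2M}\Big(\frac{\min(L_0,L_2)}{L_1}+\frac{L_*}{L_2}\Big).
\]
The form vanishes unless the two largest of $L_0,L_1,L_2$ are comparable. In that
case the right side is $O(M^{-2})$.

\emph{Intervals with $|J|\le K^{-2}$.} At each level, $e^{itA}U(t)$ has total
variation $\la1$ on $J$ in operator norm, because $\|V\|_\infty\la K^2$. By
Minkowski's inequality, the $\ell^2$ norm of the kernel of a Wiener chaos
integrated over $J$ is controlled by the same norm for free waves, maximized over
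subintervals. Apply Lemma~\ref{HS3}. If there are four waves, take one of them as
$W$ and sum over it. For $L\ge L_\Theta$ this gives
\[
\E\HS_J(\Theta;L,L)^2\la|J|L^2/L_\Theta^2,\qquad
\E\Big\|\int_Je^{itA}\Pi_{16N}f_N^{\rm nl}dt\Big\|_2^2\la|J|N^{-2-4s}.
\]
The tests of level $L_\Theta$, with $\Lambda\sim N^{C_0}$, make the first bound
hold for the actual $\Theta$. One more comparison with the free flow, at level
$N$, gives \eqref{Bt}.
\end{proof}

\subsection{Time regularity of the remainders}

\begin{definition}
At level $N$, a field $y=\Pi_Ly$ with $L\ge L_N$ is of \emph{type}
$\mathrm{(D)}$, with frequency $L$, if
\begin{gather}
\sup_\rho\|e^{i\rho A}y\|_\infty\la1,\qquad\|y\|_2\la K_N/L,\qquad\TV(y)\la K_NN^{\eta/2},\label{D1}\\
\sum_I\|y\|_{V^2(I)}^2\la K^2K_N^2/L^2,\label{D2}
\end{gather}
where $I$ runs over consecutive intervals of length $K^{-2}$.
\end{definition}

For consecutive intervals of length $1/M$ with $M\ge L$, \eqref{D1} implies
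\begin{equation}\label{D3}
\sum_I\|y\|_{V^2(I)}^2\la MN^{\eta/2}K_N^2/L^2 .
\end{equation}

\begin{lemma}\label{typeD}
Blocks are of type $\mathrm{(D)}$. So are the shifts of
$(L\max(L,N))^{-1}Q(N^2+A)\kappa_N$, for $Q\in\{\Pi_L,P_L\}$ and $L\ge L_N$.
\end{lemma}

We prove \eqref{D1} now, and \eqref{D2} at the end of this section.

\begin{proof}[Proof of \eqref{D1}]
The first two bounds follow from \eqref{flat} and $\mathrm{Boot}$. The jumps of
$\kappa_N$ have total size $\la D_N$ in $\|\cdot\|_{(N)}$. They contribute
$\la K_N^2/L\le K_NN^{\eta/2}$ to $\TV(y)$. The forcing is controlled by
\eqref{fL2}. It remains to show that
\[
N^s\|\Pi_L(F(b_N+k_N)-F(b_N))\|_2\la K_N\min(1,L/N).
\]
For $L\ge N$ this follows from \eqref{basic}. Let $L<N$. The terms other than
$h_N^\pm h_N^\pm\kappa_N^\pm$ have $L^1$ norm $\la K_N/N$, and Bernstein's
inequality applies.

If both factors $h_N$ have frequency at most $L$, only $\Pi_{CL}\kappa_N$
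contributes, and the $L^2$ norm is $\la KL/N$. If the larger frequency is $L'>L$,
only $\Pi_{CL'}\kappa_N$ contributes. The $L^1$ norm is then $\la(K/L')(L'/N)$,
and Bernstein's inequality applies again.
\end{proof}

\subsection{Structure of the coefficients and of the forcing}
By Proposition~\ref{bil} and \eqref{D3}, we have
$\sum_I\|P_Lh_N\|_{V^2(I)}^2\la K^2/L$ for $L\ge L_N$ and consecutive intervals of
length $1/L$. Express the gradient by rotation fields, and apply \eqref{kato} and
Lemma~\ref{V2}. Every current then satisfies
\begin{equation}\label{cur}
\|\mathbf j\|_{L^2([0,t_*))}^2\la K^3 .
\end{equation}

Let $\mathcal W_N(L)$ be the class of sums of $\la1$ terms of the following kinds:
\begin{enumerate}
\item[(i)] measures in time with values in $L^1$, of total mass $\la KK_N$;
\item[(ii)] functions with $\|W\|_{L^\infty_tL^2_x}\la KL$;
\item[(iii)] bounded multiples of $\dv\mathbf j$, for a current of level $N$;
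\item[(iv)] bounded multiples of $\min(L,L_\Theta)^2\Theta$, with $L_\Theta<N$.
\end{enumerate}

\begin{lemma}\label{coef}
Let $L_N\le L\le N$ and $b=h_N+Y_L$. Then $\partial_t|b|^2$, $\partial_t(b^2)$ and
$L^2(b_N^2-b^2)$ belong to $\mathcal W_N(L)$.
\end{lemma}

\begin{proof}
By \eqref{basic}, $(i\partial_t-A)b$ has total mass $\la K^2$ in $L^2$, jumps
included. Up to terms of kind (i), the two derivatives are therefore
$2\im(\bar bAb)$ and $-2ibAb$. Write
\[
b^\pm Ab=h_N^\pm A\Pi_{L_N}h_N+h_N^\pm A(1-\Pi_{L_N})h_N+Y_L^\pm Ah_N+\sum_{L'<L}b^\pm AZ_{L'} .
\]
The first term is of kind (i). By $f\Delta g=\dv(f\nabla g)-\nabla f\cdot\nabla g$,
the second and third are sums of terms of kinds (i), (ii) and (iii).

In the last term write $h_N=h_{L'}+(h_N-h_{L'})$. The difference gives a term of
kind (ii), by \eqref{basic}, and the rest is of kind (iv). The subtracted means
play no role: $\E\bar Z_{L'}AZ_{L'}$ is real, and $\E Z_{L'}AZ_{L'}=0$. The same
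splitting applies to $b_N^2-b^2=\sum_{L\le L'<N}Z_{L'}(b_N+b)$.
\end{proof}

\begin{lemma}\label{nf}
For $M\ge N$, the function $N^sM^2Q_Mf_N^{\rm l}$ is a superposition, with total
mass $O(1)$, of shifts of the terms
\begin{equation}\label{three}
Q_M(i\partial_t-A)(Wx^\pm),\qquad Q_M\big((\partial_tW)x^\pm\big),\qquad
Q_M\big(W((i\partial_t-A)x)^\pm\big),
\end{equation}
where $W\in\{|b_N|^2,b_N^2\}$ and $x$ is of type $\mathrm{(C)}$.
\end{lemma}

\begin{proof}
Set $T_\beta(W,f)=\sum_{n,n'}\beta(\lambda_n^2,\lambda_{n'}^2)\pi_{n'}(W\pi_nf)$.
Regarding $\chi_N$ as a function of $A$, we have
\[
f_N^{\rm l}=T_{(a-a')\beta_1}(|b_N|^2,\zeta_N)+T_{(-a-a')\beta_2}(b_N^2,\bar\zeta_N),
\]
where
\[
\beta_1(a,a')=2\frac{\chi_N(a)-\chi_N(a')}{a-a'},\qquad\beta_2(a,a')=-\frac{\chi_N(a)}{a+a'}.
\]
Now use the identity
\[
T_{(\pm a-a')\beta}(W,f)=(i\partial_t-A)T_\beta(W,f)-T_\beta(i\partial_tW,f)-T_\beta(W,(i\partial_t\mp A)f).
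\]
On the spectrum of $\widetilde P_N\otimes Q_M$, each $\beta_j$ equals
$N^{-\alpha}M^{-2}$ times a bump function of $(a/N^2,a'/M^2)$. We expand it in
shifts.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pA} and of \eqref{D2}]
We claim that $N^sMQ_M\widetilde\Gamma_N$ is, up to a constant, a sum of three
$L^2$-valued functions with the following properties:
\begin{enumerate}
\item[(a)] the first has total variation $\la KK_N$;
\item[(b)] the second has increments $\la|J|^{1/2}$ on intervals with $|J|\le K^{-2}$;
\item[(c)] the third has size $\la K/M$ and total variation $\la MK_N$.
\end{enumerate}

The term $g_N$ is of class (a). So is $(1-\Pi_{16N})f_N^{\rm nl}$, which involves
only the frequencies of $h_N$ above $N$. The rest of $f_N^{\rm nl}$ is of class (b)
by Lemma~\ref{avg}.

The terms \eqref{three} now carry a factor $1/M$. The third is of class (a), by
\eqref{basic}. In the second, use Lemma~\ref{coef}. The kinds (i)--(iii) give class
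(a), by Bernstein's inequality and \eqref{cur}. The kind (iv) gives class (b), by
\eqref{Bt}. The primitive of the first term is $M^{-1}e^{itA}Q_M(Wx^\pm)$, of size
$\la K/M$. Differentiate it, and use the preceding bounds, with
$\|\Theta\|_2\la1$ for the kind (iv). This shows that it is of class (c).

The claim gives $\|Q_M\Gamma_N\|_2\la N^{-s}KK_N/M$, and Proposition~\ref{pA} follows.

Next, \eqref{basic} gives $N^s\|F(b_N+k_N)-F(b_N)\|_{(N)}\la K^2K_N$. Add the jumps
and the parts (a) of all levels $M\ge N$, which carry the summable factor
$(N/M)^s$. We obtain a part of $\tilde\kappa_N$ with total variation $\la K^2K_N$ in
$\|\cdot\|_{(N)}$. On partitions of mesh at most $K^{-2}$, the squared increments of
the parts (b) and (c) add up to $\la KK_N$. Every increment of $\tilde\kappa_N$ is at
most $2K_N$. Hence its squared increments add up to $\la K^2K_N^2$, which gives
\eqref{D2}.
\end{proof}

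\section{Multilinear estimates}\label{s:multi}

In this section $\iint$ denotes the integral over $[0,t]\times\Sp$. Note that
$KK_NN^{\eta/2}=K_N^2N^{-\eta/2}$.

\subsection{Bilinear and trilinear forms}

\begin{lemma}\label{quad}
Let $W\in\mathcal W_N(L)$, and let $x,y$ have frequencies $L_x,L_y\gtrsim L$. Assume
that $x$ is of type $\mathrm{(C)}$ and $y$ of type $\mathrm{(D)}$, or that both are
blocks. Then
\[
\Big|\iint Wx^\pm y^\pm\Big|\la K_N^2N^{-\eta/2}.
\]
If $N=N_0$, the field of type $\mathrm{(C)}$ may have any level $O(N_0^{C_0})$.
\end{lemma}

\begin{proof}
For the kinds (i) and (ii), use H\"older's inequality. Otherwise cut $[0,t]$ into
intervals $I$, of length $1/\max(L_x,L_y)$ for the kind (iii) and $K^{-2}$ for the
kind (iv). By Lemma~\ref{avg}, $\mathcal B(W,x;J,L_y)\la\omega(J)^{1/2}/L_x$ for
$J\subset I$, where respectively
\[
\omega(J)=L_xL_y\|\mathbf j\|_{L^2(J)}^2\qquad\text{and}\qquad\omega(J)=L_x^2L_y^2|J| .
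\]
For blocks, this bound concerns the free wave issued from any time $t\ge\sup J$,
and it also holds with $x$ and $y$ exchanged.

Take the partitions $\mathcal P_j$ of Lemma~\ref{V2} for $y$. If $x$ is a block,
refine them by those of $x$. On each $J\in\mathcal P_j$, freeze $\tilde y$ at its
left limit at $\sup J$, and do the same with $\tilde x$ if $x$ is a block. By
Cauchy--Schwarz and the additivity of $\omega$, the first approximation of the
integral over $I$, and the difference of two consecutive approximations, are
\[
\la\omega(I)^{1/2}\big(\|y\|_{V^2(I)}/L_x+\|x\|_{V^2(I)}/L_y\big).
\]
The second term is absent if $x$ is of type (C). After $O(\log N)$ steps the error
is negligible.

Now sum over $I$. For the kind (iii), \eqref{cur} and \eqref{D3} give the bound
$K^{3/2}K_NN^{\eta/4}\min(L_x,L_y)^{-1/2}$. This suffices because
$L_x,L_y\gtrsim K$. For the kind (iv), \eqref{D2} gives $KK_N$.
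\end{proof}

\begin{lemma}\label{cub}
Let $y,z$ be of type $\mathrm{(D)}$ with frequencies $L_1\le L_2$. Assume that each
lies in the range of $P_{L_i}$ unless $L_i=L_N$. If $x$ is of type $\mathrm{(C)}$,
then
\[
\Big|\iint h_N^\pm x^\pm y^\pm z^\pm\Big|\la\frac{K_N^2N^{\eta/2}}{L_1L_2}.
\]
The same holds if $x,y,z$ are blocks of this form and $x$ has the largest frequency.
\end{lemma}

\begin{proof}
Put $x,y$ in $L^\infty$ and $z$ in $L^2$. This settles the case $L_1=L_N$, and the
contribution of $(1-S_{L_1/16})h_N$. So we may replace $h_N$ by $h'=S_{L_1/16}h_N$.
The two largest frequencies are then comparable to the number $M$ in \eqref{tn}.
In particular $L_2\sim M$.

By \eqref{kato}, $\tn f\la\|f\|_2$ for $f$ of frequency $\sim M$. If $L_1\ll M$, then
$\tn f\la(MK)^{1/2}L_1^{-1}\|f\|_2$ for $f$ of frequency $L_1$. The values of
$\tilde y$ satisfy a better bound. Indeed, by \eqref{D1},
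\[
\|h'e^{i\rho A}y\|_2^2\la\min(1,KK_N/L_1)^2\le KK_N/L_1 .
\]
Hence $\tn{\tilde y(t)}\la K_N/L_1$ in all cases, and $\tn{\tilde z(t)}\la K_N/L_2$.

Cut time into intervals $[a,a']$ of length at most $1/M$. Let $B_t$ be the bilinear
form that defines $\mathcal T(x;[a,t])$. The integral over $[a,a']$ equals
\[
B_{a'}(\tilde y(a'),\tilde z(a'))-\int_a^{a'}\big(B_t(d\tilde y,\tilde z)+B_t(\tilde y,d\tilde z)\big),
\]
with one-sided limits at the jumps. By \eqref{Tb} and \eqref{D1}, the sum over the
intervals is
\[
\la\frac{K_N^2}{L_1L_2}+\frac{K_NN^{\eta/2}}M
\Big(\Big(1+\frac{(MK)^{1/2}}{L_1}\Big)\frac{K_N}{L_2}+\frac{K_N}{L_1}\Big),
\]
which gives the claim.

If $x$ is a block, we also freeze $\tilde x$ at time $t$. This produces one more
term, containing $d\tilde x$. To it we apply \eqref{Tb} with the block $y$ in the
role of $x$. The result is $\la M^{-1}\TV(x)K_N/M$, which is acceptable.
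\end{proof}

\subsection{Proof of Proposition \ref{pB}}
We multiply \eqref{dH} by $N^{2s}$ and treat its terms in turn. We write $b$ and
$\kappa$ for $b_N$ and $\kappa_N$.

\smallskip
\noindent\textbf{Case 1: The first line.}
For the quadratic terms, write $\kappa=\sum_{M\ge N}Q_M\kappa$ and apply
Lemmas~\ref{coef} and~\ref{quad} with $L=N$. For the cubic term, write
$i\partial_tb=Ah_N+AY_N+\Pi^NF(b)-\mu_Nb$. Then
\[
N^{-s}|(F(\kappa),\partial_tb)|\la N^{-s}\big(K\|\kappa\|_{H^1}+N^2\|\kappa\|_2^2+K^2\|\kappa\|_2\big)
\la N^{-s}K_N^2 .
\]

\smallskip
\noindent\textbf{Case 2: The term $N^2b^2\bar\kappa^2$.}
Write
\[
\kappa^2=(\Pi_{L_N}\kappa)^2+\sum_{L>L_N}P_L\kappa\,(\Pi_L+\Pi_{L/2})\kappa .
\]
The first term contributes $\la N^2\|b\|_2^2(L_N/N)^2\la K_N^2N^{-\eta}$.

For $L\le N$ we must estimate $L^2\iint b^2\bar x\bar y$, where $x,y$ are blocks of
frequency $\sim L$ and $x=P_Lx$. By Lemmas~\ref{coef} and~\ref{quad}, we may replace
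$b^2$ by $W=(h_N+Y_L)^2$. For $L>N$ we keep $W=b^2$, use $N^2\le L^2$, and split the
second factor into the blocks $Q_M\kappa$. In both cases set
\[
B(W,x,y)=\sum_{n,n'}\frac{L^2}{\lambda_n^2+\lambda_{n'}^2}\int W\,\overline{\pi_nx}\;\overline{\pi_{n'}y}.
\]
Then
\[
iL^2\!\int W\bar x\bar y=\frac d{dt}B(W,x,y)-B(\partial_tW,x,y)
-B(W,(\partial_t+iA)x,y)-B(W,x,(\partial_t+iA)y).
\]
Expand the multiplier in shifts and integrate in time. The boundary terms are
$\la1$. Lemma~\ref{quad} controls the second term. The last two are
$\la\sup_t\|W\|_2(\TV(x)+\TV(y))\la KK_NN^{\eta/2}$.

\smallskip
\noindent\textbf{Case 3: The term $N^{2-s}|\kappa|^2b\bar\kappa$.}
The part $Y_N$ of $b$ contributes $\la N^{-s}K_N^2$. For the part $h_N$, split each
$\kappa$ into blocks, of frequencies $L_1\le L_2\le L_3$. Lemma~\ref{cub} gives
\[
N^{2-s}\min(1,L_1/N)\min(1,L_2/N)\frac{K_N^2N^{\eta/2}}{L_1L_2}\le K_N^2N^{-s+\eta/2}.
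\]

\smallskip
\noindent\textbf{Case 4: The forcing.}
The pairing with $F(b+k_N)-F(b)$ contributes $\la K^2$, by \eqref{basic} and
\eqref{fL2}. For $M\ge N$ we claim that
\begin{equation}\label{force}
M^s\Big|\int_0^t\big((N^2+A)\kappa_N,i\ff_M\big)\Big|\la K_M^2M^{-\eta/2}.
\end{equation}
Multiplying by $(N/M)^s$ and summing over $M$ then completes the proof.

We work at level $M$. A field of type (D) at level $N$, of frequency at least $L_M$,
is also of type (D) at level $M$. For $L\ge M$, Lemma~\ref{typeD} gives
$Q_L(N^2+A)\kappa_N=L^2y$ with $y$ of type (D).

For $f_M^{\rm l}$, we pair $y$ with the terms \eqref{three}. The first gives
$\la K(1+\TV(y))$ after an integration by parts in time. The second is covered by
Lemma~\ref{quad}. The third gives
$\la\|W\|_2\|(i\partial_t-A)x\|_2\|y\|_\infty\la K^2$.

For $\Pi_{16M}f_M^{\rm nl}$, use the last bound of Lemma~\ref{avg} and freeze
$\tilde y$ as in the proof of Lemma~\ref{quad}. This gives $\la KK_M$. The rest of
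$f_M^{\rm nl}$, and all the terms \eqref{gN} except the first, are $\la M^{-2s}K_M$
in $\|\cdot\|_{(M)}$. They contribute $\la M^{-s}K_M^2$.

It remains to treat $h_Mk_MZ_M$. The function $M^sZ_M$ is a superposition of fields
of type (C). Split the other two factors dyadically, starting from $\Pi_{L_M}$:
\[
(N^2+A)\kappa_N=\sum_{L\ge L_M}L\max(L,N)\,y_L,\qquad
\kappa_M=\sum_{L'\ge L_M}\min(1,L'/M)\,z_{L'} .
\]
The fields $y_L$ and $z_{L'}$ are of type (D). If $L\lesssim\max(L',M)$,
Lemma~\ref{cub} bounds the contribution to \eqref{force} by
\[
M^{-s}\frac{\max(L,N)}{\max(L',M)}K_M^2M^{\eta/2}\lesssim K_M^2M^{-s+\eta/2}.
\]
Otherwise $h_M$ must have frequency $\sim L$, and H\"older's inequality gives
$M^{-s}L^2(K/L)(K_M/L)$. This proves \eqref{force}.
\qed

\subsection{Proof of Proposition \ref{pC}}
Let $X=u-h$ and $\mathcal N(X)=2h|X|^2+\bar hX^2$. Between corrections, $E(h)$ is
constant and $(\dot h,h)=0$. Equations \eqref{NLSN} and \eqref{bN} give
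\begin{equation}\label{dE}
\dot{\mathcal E}=-(\dot h,\mathcal N(X)+F(X))-(\dot h,F'(h)(1-\Pi^{N_0})X)+\mu_{N_*}(\dot h,X).
\end{equation}
We have $X=k_{N_0}+\sum Z_N+(1-\Pi^{N_0})v$. The last term is negligible, because
$\|\dot h\|_2\|(1-\Pi^{N_0})v\|_2\lesssim N_0^{-400}$. By \eqref{basic},
\begin{equation}\label{hdot}
\Big|\int\dot h\bar f\Big|\lesssim N_0^{C\ep}K\|f\|_{(N)}\qquad\text{for all }N\ge N_0 .
\end{equation}

Put $X_N=b_N-h=Y_N+h_N-h$, which is $O(1)$ in $L^\infty$. The four scalars among
the tests of level $N$ are
\begin{equation}\label{scalars}
\begin{gathered}
(\dot h,Z_N),\qquad(i\dot h,Z_N),\qquad(\dot h,F'(h)(1-\Pi^{N_0})Z_N),\\
q_N=\big(\dot h,\ \mathcal N(Y_N+Z_N)-\mathcal N(Y_N)+F(X_N+Z_N)-F(X_N)\big).
\end{gathered}
\end{equation}
By \eqref{hdot}, the first two are $\la KN^{-s}$. Hence $(\dot h,X)$, $(i\dot h,X)$
and $(\dot h,X_N)$ are $O(K^2N_0^{-s+\eta+C\ep})$. This controls $\mathcal E-E(h)$
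and the last term of \eqref{dE}.

Let $\psi$ be one of $hY_N$, $hZ_N$, $X_N^2$, $X_NZ_N$, $Z_N^2$, up to conjugations.
By \eqref{basic} and Bernstein's inequality,
$\|\psi\widetilde P_Ng\|_{(N)}\la NK\|g\|_2$. For Gaussian $G$ the same bound holds
in mean square. For $\psi=h^\pm h^\pm$ it holds with $K^2$ in place of $K$.

The third scalar is therefore $\la K^3N^{-s}$. It vanishes unless
$N\gtrsim N_0^{C_0}$, so the second term of \eqref{dE} is negligible. The Gaussian
mean of $q_N$ is $2\sigma_N(\dot h,X_N)$. By the Poincar\'e inequality and
\eqref{hdot}, its standard deviation is $\la K^2N^{-s}$. Thus $|q_N|\la K^2N^{-s}$.

The terms of $(\dot h,\mathcal N(X))$ that contain $k_{N_0}$ have the coefficients
$\partial_t|h|^2$ and $\partial_t(h^2)$. By Lemmas~\ref{coef} and~\ref{quad}, their
time integral is $O(N_0^{-2s}K_{N_0}^2)$.

Set $X_{N_*}=X$ and $h_{N_*}=v$. The rest of $(\dot h,\mathcal N(X)+F(X))$
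telescopes into
\[
\sum_Nq_N+\sum_N\big(\dot h,F(X_{2N})-F(X_N+Z_N)\big).
\]
The difference $X_{2N}-X_N-Z_N=h_{2N}-h_N$ is $O(KN^{-s+\eta})$ in
$\|\cdot\|_{(N)}$, and $\la N^{-s}$ in $L^\infty$. By \eqref{hdot}, each term of the
second sum is $\la K^2N^{-s+\eta}$. Summing over $N\ge N_0$ and integrating in time
completes the proof.
\qed

\end{document}
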